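\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\st}{st}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Realizing Fields, Algebras and Denominators by Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a non-real number field and $A$ a quaternion algebra over $K$. We show that some closed hyperbolic $3$-manifold has invariant trace field $K$ and invariant quaternion algebra $A$, which proves Neumann's Realization Conjecture. If $A$ is a division algebra, the manifold can be chosen with integral traces. More generally, the primes in the denominators of its traces can be any finite set of primes at which $A$ is unramified.
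\end{abstract}
\maketitle

\section{Introduction}
A hyperbolic $3$-manifold of finite volume determines a non-real number field $K\subset\C$, its invariant trace field, and a quaternion algebra $A$ over $K$. W.~Neumann \cite{N} conjectured that these invariants satisfy no further restriction.

\begin{conjecture}\label{conj}
Every pair $(K,A)$, with $K\subset\C$ a non-real number field and $A$ a quaternion algebra over $K$, comes from a hyperbolic $3$-manifold of finite volume.
\end{conjecture}

He also suggested, more tentatively, that denominators can be prescribed. Let $S(M)$ be the finite set of primes of $K$ at which some trace $\tr\gamma^2$, $\gamma\in\pi_1M$, is not integral. The algebra $A$ is unramified at these primes, because an element of norm one in a $p$-adic division algebra has integral trace.

\begin{question}\label{ques}
Let $S$ be a finite set of primes of $K$ at which $A$ is unramified. Is there a hyperbolic $3$-manifold $M$ with invariants $K$ and $A$ and with $S(M)=S$?
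\end{question}

Arithmetic manifolds settle the case in which $S$ is empty, $K$ has one complex place, and $A$ ramifies at all real places. Neumann and Reid realized the non-real multiquadratic fields \cite{MR,N}, and \cite{GH} gives experimental evidence for other fields. In dimension two, Jeon \cite{J} realized every possible pair $(K,A)$ in every genus $g\ge2$. Kahn and Markovic \cite{KM0} announced a realization by surfaces with integral traces when $A$ is a division algebra; see \cite{CD} for related work in fixed genus. Jeon's method varies the hyperbolic structure on one surface, and Mostow rigidity rules this out in dimension three. We prove the following.

\begin{theorem}\label{main}
Conjecture \ref{conj} is true, and the manifold can be chosen closed.
\end{theorem}

This follows from a more precise result. It answers Question \ref{ques} for all division algebras and, with $S=\emptyset$, gives the three-dimensional form of the theorem of Kahn and Markovic.

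\begin{theorem}\label{precise}
Let $K$, $A$ and $S$ be as in Question \ref{ques}. If $A\cong M_2(K)$, assume that $K$ has at least $4-|S|$ archimedean places. Then there is a closed orientable hyperbolic $3$-manifold $M$ with invariant trace field $K$, invariant quaternion algebra $A$, and $S(M)=S$. Outside the arithmetic case above, such manifolds occur in infinitely many commensurability classes.
\end{theorem}

To deduce Theorem \ref{main}, take $S$ empty if $A$ is a division algebra, and take any three primes otherwise.

As Neumann proposed in \cite{N}, we look for $\pi_1M$ inside an irreducible lattice $\Lambda$ of a product $\SL_2(\C)\times H$. We build manifolds with boundary from genus three handlebodies with holonomy in $\Lambda$. In Section \ref{partI} we show that such a manifold can be enlarged, at controlled cost, until its boundary has only finitely many local types. In Section \ref{partII} we show that a large boundary of this kind can be replaced by one of half the size. Some boundary must then recur, and gluing its two occurrences closes the manifold. Two computations are postponed to Section \ref{fill}.

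Several ideas are borrowed. Matching equidistributed pairs of pants comes from Kahn and Markovic \cite{KM1,KM2}. Our handlebodies are deformations of the octahedral pieces of fully augmented links \cite{P}. Lemma \ref{fine} was suggested by Brooks's continued fractions \cite{B}, and Lemma \ref{thick} uses the slices of horospheres found in Young \cite{Y}.

\section{Preliminaries}

\subsection{The Lattice}
For the arithmetic background, see \cite{MR}. Let $G=\SL_2(\C)$, and let $\Lambda$ be the group of norm one elements of a maximal $\mathcal O_{K,S}$-order in $A$. Let $H$ be the product of the groups $\SL_2(K_v)$, where $v$ runs over $S$ and over the archimedean places, other than the given one, at which $A$ splits. Then $\Lambda$ is an irreducible lattice in $G\times H$. It is cocompact if $A$ is a division algebra, and otherwise $H$ has at least three factors. If $H$ is trivial, a torsion-free subgroup of finite index in $\Lambda$ proves Theorem \ref{precise}. So we assume that $H$ is nontrivial. Then $\Lambda$ is dense in $G$.

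Let $Y$ be the product of the hyperbolic spaces and trees on which $H$ acts. Fix $x_0\in\HH^3$ and $o\in Y$, with $o$ a vertex in each tree. The \emph{depth} $d(x,y)$ of a point of $\HH^3\times Y$ is its distance from the orbit $\Lambda(x_0,o)$. A \emph{frame} is an element $z\in G\times H$, and its depth is that of $z(x_0,o)$. We give $X=\Lambda\backslash(G\times H)$ volume one. By reduction theory, the part of depth greater than $R$ has volume $O(e^{-cR})$. Let $\psi_T$ be the function $\max(0,\min(1,T-\dist(o,ho)))$ on $H$, scaled to have integral one.

\begin{lemma}\label{count}
There are $\kappa,C>0$ with the following property. Let $\varphi$ be a function on $G$ whose supremum and Lipschitz constant are at most $D\ge2$, supported on matrices of norm at most $D$. For all frames $z,z'$ and all $T\ge 2$, writing $(g,h)=z^{-1}\lambda z'$, we have
\[
\Big|\sum_{\lambda\in\Lambda}\varphi(g)\psi_T(h)-\int_G\varphi\Big|\le CD^Ce^{C(d(z)+d(z'))-\kappa T}.
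\]
\end{lemma}
\begin{proof}
Since $\Lambda$ is a congruence lattice, the representation of $H$ on $L^2_0(X)$ has a dense set of matrix coefficients in $L^p$ for some finite $p$ \cite{Cl}. Hence $\psi_T$ acts on $L^2_0(X)$ with norm $O(e^{-\kappa'T})$ \cite[Theorem 4.5]{GN}. Our sum is the kernel of the operator $\varphi\otimes\psi_T$ at $(z,z')$. Average it over $\epsilon$-balls about $z$ and $z'$. The average differs from $\int\varphi$ by $O(D^C\epsilon^{-C}e^{C(d(z)+d(z'))-\kappa'T})$. Averaging changes the sum by at most $C\epsilon D^C$ times a similar sum with a larger bump and with $\psi_{T+2}$. That sum is $O(D^Ce^{C(d(z)+d(z'))})$, by the same averaging with $\epsilon=1$. Now take $\epsilon=e^{-\kappa''T}$ with $\kappa''$ small.
\end{proof}

In particular, for each $\epsilon>0$ there is a $C$ such that, for all $a,b\in G$ and $y,y'\in Y$, some $\lambda\in\Lambda$ satisfies
\begin{equation}\label{short}
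\|a^{-1}\lambda b-1\|<\epsilon,\qquad \dist(y,\lambda y')\le C\big(1+d(ax_0,y)+d(bx_0,y')\big).
\end{equation}

\begin{lemma}\label{thick}
There are sets $Y_x\subset Y$, for $x\in\HH^3$, and a constant $C_1$ such that:
\begin{enumerate}
\item if $y\in Y_x$ then $d(x,y)\le C_1$, and every $y\in Y$ lies within $C_1(1+d(x,y))$ of $Y_x$;
\item every $L$-Lipschitz map from the boundary of the unit interval or unit square to $Y_x$ has a $C_1L$-Lipschitz extension with values in $Y_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $X$ is compact, take $Y_x=Y$, which is CAT(0). Otherwise each $\xi\in\mathbb P^1(K)$ has a logarithmic height $\beta_\xi$ on $\HH^3\times Y$. It is a combination, with positive coefficients, of the Busemann functions of the factors, increasing toward $\xi$. After subtracting a constant, the horoballs $\{\beta_\xi>0\}$ are disjoint by the product formula. Their union is $\Lambda$-invariant, and its complement is cocompact by Mahler's criterion. Let $Y_x$ be the slice of this complement over $x$. Moving away from $\xi$ in one factor proves (1).

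For (2), first extend to a Lipschitz map $f$ into $Y$. We modify $f$ on the preimage $U$ of each horoball. Take a Whitney triangulation of $U$ and subdivide it barycentrically, so that its vertices are properly colored by $1,2,3$. Assign these colors to three factors of $Y$. For a vertex $w$ of color $i$, let $y(w)$ be the value of $f$ at a nearest point of $\partial U$. Choose a line in the $i$th factor through $y(w)_i$ that ends at $\xi$.

Let $z$ have barycentric coordinates $s_i$ in a simplex with vertices $w_i$. Move the $i$th coordinate of $f(z)$ the fraction $\min(1,8s_i)$ of the way to $y(w_i)_i$. Then slide the coordinates with $s_i>1/8$ along their lines, by amounts proportional to $s_i-1/8$, until $\beta_\xi=0$. All displacements are $O(L\dist(z,\partial U))$, and the $s_i$ have Lipschitz constant $O(1/\dist(z,\partial U))$. So the new map is $O(L)$-Lipschitz and agrees with $f$ on $\partial U$.
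\end{proof}

\subsection{Chambers}
A \emph{labelled graph} is a finite connected graph with an element of $G$ on each oriented edge, opposite orientations carrying inverse elements. It is considered up to gauge, that is, up to multiplication at the vertices. For a \emph{$\Lambda$-graph}, the labels and the gauge lie in $\Lambda$.

Fix a small absolute constant $\epsilon_0$. A cycle is a \emph{curve} if its holonomy has trace $-2\cosh(\ell/2)$, with $\Re\ell>0$ and $|\ell|^2\le\epsilon_0$. We use the parameters
\[
t=\ell^2,\qquad u=2\pi i/\ell,\qquad\text{so that}\quad t=-4\pi^2/u^2,\quad \Im u>0 .
\]
A \emph{face} is a labelled theta graph whose three cycles are curves, together with a cyclic order of its three arcs. It represents a cooriented pair of pants, and the cyclic order orients its curves.

Let $c$ be an oriented curve with $L$ edges, and number the vertices of its universal cover by $\Z$. A face containing $c$ consists of $c$ and a chord. A \emph{placement} of the face is a pair of lifts $p<q<p+L$ of the two ends of the chord. Consider the common perpendicular from the axis of $c$ to the axis of the curve formed by $[p,q]$ and the chord. Its initial unit vector is the \emph{foot} of the placement. The unit normal vectors of an axis form a torsor under $\C/2\pi i\Z$. Passing from $(p,q)$ to $(q,p+L)$ moves the foot by $\ell/2$, since the two seams of a pair of pants bisect its cuff.

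For two placed faces $P,P'$ containing $c$, let $\tau$ be the displacement of the foot and $\Delta$ the displacement of $(p+q)/2$. Then
\[
\mu(P,P')=\tau/\ell-\Delta/L\ \in\ \C/u\Z
\]
is additive and does not depend on the placements. It is also unchanged if all edges are subdivided into the same number of parts.

A \emph{chamber} is a labelled graph of rank three that is the union of four embedded paths $g_0,\dots,g_3$ with common endpoints, any three of which span an embedded face. It has four faces and six curves. A curve together with the two faces containing it is a \emph{corner}.

Regard the $g_i$ as unit vectors for the form $\frac12\tr(gh^{-1})$. Their Gram matrix has off-diagonal entries near $-1$ and determinant near $-16$. So the labelling is determined by the six numbers $t$, which can be chosen freely, and by the sign of $\det(g_0,\dots,g_3)$. This sign orients the simplex $(0123)$, and we give the faces the induced cyclic orders.

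At the corner $01$, use the placements given by the paths $g_i$, so that $|\Delta|\le2L$. Project $g_2$ and $g_3$ orthogonally to the span of $g_0$ and $g_1$. The cosine of the angle between the remaining components is $\cosh\tau$. In terms of Gram determinants $D_I$, this gives
\[
\sinh^2\tau=\sinh^2(\ell_{01}/2)\,\frac{D_{0123}}{D_{012}D_{013}} .
\]
Thus $\tau/\ell_{01}$ is a holomorphic function $M$ of the six numbers $t$. If only $t_{23}$ is nonzero, then $D_{012}=D_{013}=-4$ and $D_{0123}=-16\cosh^2(\ell_{23}/4)$. We choose the orientation convention so that
\begin{equation}\label{M}
M(0)=\frac i2,\qquad \frac{\partial M}{\partial t_{23}}(0)=\frac i{64},\qquad M(\bar t)=-\overline{M(t)} .
\end{equation}
The \emph{parameter} of the corner is the complex number $\mu=M-\Delta/L$. It satisfies $|\mu|\le3$ and $\frac14\le\Im\mu\le1$. The \emph{mirror} of a chamber has conjugate labels and reversed cyclic orders. Its corners have parameters $-\bar\mu$.

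\subsection{Blocks}
Take finitely many $\Lambda$-chambers, and glue some of their faces in pairs by isomorphisms of $\Lambda$-graphs that reverse the cyclic orders. The corners link up into chains and cycles, called open and closed \emph{books}. Each book surrounds one curve. Write $\sigma$ for the sum of the parameters in a book. We call the result a \emph{block} if
\begin{itemize}
\item in each closed book, the return map on the curve is the identity and $\sigma=u$;
\item in each open book, $\Im\sigma<\Im u$.
\end{itemize}
The \emph{gap} of an open book is $\omega=u-\sigma$.

The \emph{boundary} $\partial W$ of a block $W$ consists of its unglued faces, joined in pairs along the curves of the open books. We write $|\partial W|$ for the number of these faces. Two faces joined along a curve form a \emph{hinge}. A hinge determines its gap, because it determines $\omega$ modulo $u$ and $0<\Im\omega<\Im u$.

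\begin{lemma}\label{manifold}
A connected block without boundary gives a closed orientable hyperbolic $3$-manifold. Its group lies in $\Lambda/\pm1$ and contains a conjugate of the group of each chamber.
\end{lemma}
\begin{proof}
When all $t$ vanish, the group of a chamber is the rotation subgroup of the group generated by reflections in four mutually tangent circles. Its convex core consists of two regular ideal octahedra glued along four pairs of triangles. The other triangles form four thrice-punctured spheres, one for each face. Each corner is a cusp whose cross-section is an annulus made of two squares.

Orient the curves of the block, and send each ideal vertex to the attracting fixed point of the corresponding element. Since $\epsilon_0$ is small, we get convex ideal octahedra close to the regular one. They fit together, because the two triangles on a face depend only on that face and the chosen orientations. Each edge lies in four octahedra, has trivial holonomy, and has angle close to $2\pi$. So its angle is exactly $2\pi$. We obtain a hyperbolic structure, with holonomy in $\Lambda/\pm1$, on a manifold with one torus end for each book.

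Put the fixed point of a book at infinity, and follow the sides of the squares across its annuli. Crossing a corner multiplies a side vector by $e^{\pm\tau}k(P')/k(P)$. Here $k$ depends only on the placed face, and the quotient is close to $1$. The same holds, with $\tau=\ell/2$, for a change of placement. So a simple loop crossing each annulus once has logarithmic holonomy $\pm\ell\sigma=\pm2\pi i$. By \cite[\S4.5]{T}, the completion is a closed hyperbolic manifold.
\end{proof}

\section{Proof of Theorem \ref{precise} (Part I)}\label{partI}
Fix a large number $N$, depending only on $\Lambda$, and put $t_N=4\pi^2/N^2$. A curve is \emph{good} if $|\Re u|<1$ and $\Im u>N-1$. It is \emph{standard} if $|u-iN|<1$. Unless we say otherwise, constants $C$ may depend on $\Lambda$ and $N$. We may subdivide all edges of a block into the same number of parts, and we assume that every curve has at least three edges.

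\subsection{Layers}
A \emph{layer} closes all open books of a block and creates a new boundary. We first describe its graph. A \emph{tail} is a new edge attached at one end, and a \emph{rod} is a new path of four edges.

\emph{Collars.} In each boundary face $P$, choose a branch vertex $p$ and another vertex $q$. Attach a tail at each, and join the two tips by a rod. The rod and the three embedded paths from $p$ to $q$ in $P$ define a chamber with face $P$. On each of its other three faces put one more chamber, using a further rod between the same tips. These four chambers form the \emph{collar} of $P$.

\emph{Fillings.} At a hinge with curve $c$, the two collars leave a smaller gap. We fill it with a row of chambers containing $c$, called \emph{slots}. The faces between the slots are \emph{pages}. A page consists of $c$ and a rod joined to $c$ through two tails. The two pages of a slot share both tails, except in a few slots, called \emph{moves}, where they share only one.

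One move at each end of the row replaces the tail at $q$ by a tail at the vertex where the paths from $q$ reach $c$. The other moves carry a placement $(p,q)$ to a placement $(p',q')$ with $|p-p'|<L$. They change one coordinate at a time, monotonically, within the strip $0<q-p<L$. Twenty moves suffice. The curve of a slot opposite to $c$ is its \emph{rim}, and the other four curves are its \emph{sides}.

\emph{Digits.} In a slot that is not a move, the rim consists of two rods and has eight edges. A \emph{digit} is a closed book around such a rim, made of the slot and further chambers. Its new pages use rods attached at antipodal vertices of the rim. From one page to the next, the two attaching points either stay fixed or both advance by one edge. They stay fixed in the first and last of the added chambers. The total advance is a multiple of eight and may have either sign. A slot is \emph{plain} if it is not a move and is not part of a digit.

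Each new boundary face consists of a subtree of an old boundary face and at most $16$ new edges. Each new open book has at most four corners. Once the numbers $t$ of the new curves are chosen, the labels in $G$ are determined chamber by chamber. A book closes up exactly when $\sigma=u$.

A \emph{piece} is a single chamber or a digit. Two boundary faces of a piece share at most one curve. A block is \emph{carried by a graph} if its chambers map to one $\Lambda$-graph, compatibly with the gluings and injectively on each face. A block is \emph{admissible} if
\begin{itemize}
\item it is divided into pieces, and all curves other than the rims closed by digits are good;
\item for each good curve, the pieces around it, taken as separate copies and glued along the faces containing it, form a block carried by a graph;
\item all gaps satisfy $|\Re\omega|<100$ and $\Im\omega>N/2$.
\end{itemize}
The second condition is automatic for an open book, by taking unions along faces. It holds for a book closed by a layer, since we only add tails and rods to the graph of the open book.

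The next two lemmas are proved in Section \ref{fill}. In both, the gap $\omega$ left by the collars satisfies $|\Re\omega|\le120$ and $\Im\omega\ge N/3$. The value $t=0$ is allowed as a limiting value in the formula for $M$.

\begin{lemma}\label{coarse}
Let $c$ be good, suppose that the other curves of the two end pages have $|t|\le2t_N$, and let $t_*\in\{0,t_N\}$. Then the gap has a filling by slots and digits with at most $C\Im\omega$ chambers. It has at least $N/10$ plain slots, among them the first and the last. Every new open curve has $t=t_*$, except for the rim of one interior plain slot, which has $|t-t_N|\le N^{-4}$.
\end{lemma}

\begin{lemma}\label{fine}
Let $m$ be large, let $c$ be standard, and suppose that the other curves of the end pages have $|t|\le Cm^{-2}$. There is a filling with $O(\log m)$ chambers, in which some rims are closed by digits and some good rims are closed by further fillings, and there are values $t$ for its curves, with the following properties. All the inner books close. The parameters of the slots at $c$ add up to $\omega+O(m^{-30})$. Every new open curve satisfies
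\begin{equation}\label{pin}
u\in i\R,\qquad \big|u-i(2m\Im\sigma+\sqrt m\,)\big|\le1 .
\end{equation}
The row at $c$ has at most $C$ slots. At least two of them are plain with open rims, and these include the first and last.

Moreover, let $t(c)$ and the values $t$ of the open curves vary in the polydisc $|t|\le\epsilon_0$. Then the values $t$ that close the inner books are unique and depend holomorphically on them.
\end{lemma}

\subsection{Separating the Old Edges}
\begin{lemma}\label{isolate}
Suppose that the faces of $\partial W$ have at most $r$ edges. Call their vertices and edges \emph{old}, and everything added later \emph{new}. The tails can be chosen so that, after $\lceil\log_2r\rceil+1$ layers, each boundary face has a new branch vertex, and its old part is empty, a vertex, or one edge. Further layers with this property can be built with all tails attached at new vertices.
\end{lemma}
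\begin{proof}
In the first layer, let $p$ and $q$ be the two branch vertices. The pages of a slot share a tail, and its tip is a branch vertex of the two outer faces of that slot. Hence each resulting face has a new branch vertex, and its old part is a tree or is empty. The same is clear for collars and digits. We keep these two properties in later layers.

Let $r'$ be the largest number of old edges on a boundary curve. In each face take $p$ to be a new branch vertex. Removing $p$ leaves a tripod that contains the old tree. Choose $q$ at the middle of a longest old path, or at the other branch vertex if there is no old part. Each of the three paths from $p$ to $q$ then has at most $\lceil r'/2\rceil$ old edges.

On a curve $c$, the new vertices form an arc. Choose the placements so that $p$ moves within this arc. The number of old edges in $[p,q]$ is then a monotone function of $q$ alone. So both arcs cut off by each page have at most $\lceil r'/2\rceil$ old edges. The same bound follows for all new sides and rims. The subtree of the previous boundary contained in an outer face has a leaf at a new vertex $p$, so its old part remains connected. Iterating brings $r'$ down to $1$. Any two edges of a face lie on a common curve, which proves the first statement.

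For the second, the branch vertex $p$ has a new neighbor on each of its three curves. Take $q$ to be one of them. On each curve $c$, first move the second tail to a new neighbor of $p$ on $c$. Then slide this pair of adjacent vertices along the arc of new vertices, one end at a time.
\end{proof}

\subsection{Reduction to Finitely Many Hinges}
A \emph{marking} of a $\Lambda$-graph assigns a point $y_v\in Y$ to each vertex, equivariantly under changes of gauge. The \emph{length} of an edge $e=(v,w)$ is $\dist(y_v,\lambda_ey_w)$. A face has a gauge over $G$ in which the holonomies of all embedded paths lie in a fixed compact set. This gauge gives a point $x_v\in\HH^3$ at each vertex, well defined up to bounded distance. The \emph{depth} of $y_v$ is $d(x_v,y_v)$.

A boundary has \emph{size} at most $h$ if its faces can be marked so that all lengths and depths are at most $h$, and the two markings of the curve of each hinge differ by at most $h$.

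For constants $r_0,h_0$ fixed below, call $\partial W$ \emph{basic} if its curves are standard, its faces have at most $r_0$ edges, its size is at most $h_0$, and the two faces of each hinge are distinct. Basic boundaries of admissible blocks contain only finitely many isomorphism types of hinges. Indeed, the lengths $\ell$ and the gap are bounded, so a hinge has a gauge over $G$ with bounded labels. A gauge change in $\Lambda$ moves each $(x_v,y_v)$ into a fixed compact set. The labels then lie in a compact subset of $G\times H$.

\begin{proposition}\label{reduce}
Let $W$ be admissible. Suppose that the faces of $\partial W$ have at most $r$ edges, that $\partial W$ has size at most $h\ge2$, and that its curves have $\log|u|\le h$. Then subdivisions and layers turn $W$ into an admissible block $W'$ with basic boundary, where
\[
|\partial W'|\le C(r)\,h^{C}\sum_{\text{hinges of }\partial W}\Im\omega .
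\]
\end{proposition}
\begin{proof}
We first describe one layer. Give the new curves of the collars the value $t_N$, and apply Lemma \ref{coarse} with $t_*=t_N$. Gauge so that all tails, and three edges of each rod, have label $1$. Mark each new vertex like the vertex from which it hangs. The collar of a face $P$ uses the marking of $P$. In the filling between $P$ and $P'$, we use the marking of $P$ on $c$ up to some plain slot, and that of $P'$ afterwards.

By \eqref{short}, we can replace the label of the last edge of each rod by an element of $\Lambda$ that is $\epsilon$-close to it in a bounded gauge of its chamber. We fix $\epsilon=\epsilon(N)$ so small that all chambers remain chambers and all new open curves are standard. Closed books stay closed, since $\sigma/u$ is an integer that varies continuously.

The points of $\HH^3$ belonging to the slots lie within $C\log|u|$ of those of $P$. So depths increase by at most $C\log|u|$. The largest difference $\delta$ between the markings at a hinge does not increase. The new edges have length at most $2\delta+C(1+\text{depth})$. After one layer, therefore, all curves are standard, the size is at most $Ch$, and there are at most $C\sum\Im\omega$ faces. Each further layer multiplies the number of faces by at most $C$.

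Now we proceed in rounds. Suppose that a round starts with size $h$, and let $k$ be an integer. Use Lemma \ref{thick} to move the markings into the sets $Y_{x_v}$, and to join the two ends of each edge by a path in such a set. Subdivide all edges into $k$ parts and mark them along these paths. At each hinge, also join the two markings of each original vertex of $c$ by such a path, divided into $k$ steps.

Each original edge of $c$ now gives a loop of $4k$ points. They lie within distance $C$ of a single set $Y_x$. Fill the loop by Lemma \ref{thick}, and restrict the filling to a $k\times k$ grid. This gives $k+1$ markings of $c$, leading from that of $P$ to that of $P'$. Their depths are bounded. Their edge lengths and successive differences are at most $C_2h/k+C$, where $C_2$ depends only on $C_1$. Fix $k\ge6C_2$, and take $N\ge10k$.

Build the $s=\lceil\log_2(kr)\rceil+1$ layers of Lemma \ref{isolate}. In the first of them, pass through the $k+1$ markings of $c$ in turn, changing at $k$ plain slots. In the others, proceed as above. At the end of the round, the size is at most $h/2+C(r)$, and each face has at most $1+16s$ edges. For a suitable $r_0$, this number is less than $r$ when $r>r_0$, and at most $r_0$ when $r\le r_0$. So, for a suitable $h_0$, the boundary is basic after $C(r)+O(\log h)$ rounds.
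\end{proof}

\section{Proof of Theorem \ref{precise} (Part II)}\label{partII}
The main step is the following.

\begin{proposition}\label{halve}
There is an $n_0$ with the following property. Let $W$ be admissible with basic boundary, and let $|\partial W|\ge n_0$. After subdivision, $W$ is contained in an admissible block $W'$ with basic boundary, such that all books of $W$ are closed in $W'$ and $|\partial W'|\le|\partial W|/2$.
\end{proposition}

We will glue boundary faces to each other so that long chains of corners share one curve. This requires nearly equal numbers of faces with the two coorientations. We get such faces from the measures described next.

\subsection{Random Labellings}
Let $m$ be a large integer, and put $T=(\log m)^6$. Let $\G$ be a graph with $O(\log m)$ edges. A function $\Phi\geq0$ on $G^{\text{edges}}$ is \emph{tame} if its supremum, its Lipschitz constant and the norms of the matrices in its support are at most $\exp O((\log m)^3)$. An error is \emph{negligible} if it is $O(\exp(-c(\log m)^5))$ for some $c>0$.

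Choose a frame $z_v$ at each vertex, according to Haar measure on the part of a fundamental domain of depth at most $(\log m)^5$. Give a choice of labels $\lambda_e\in\Lambda$ the weight
\begin{equation}\label{weight}
\Phi\big((g_e)_e\big)\prod_e\psi_T(h_e),\qquad (g_e,h_e)=z_v^{-1}\lambda_ez_w\quad\text{for } e=(v,w).
\end{equation}
Keeping only the $\Lambda$-graph and the marking $y_v=z_vo$, we get a measure $\nu[\Phi]$. Let $\Phi_*$ be the image of the measure $\Phi\,dg$ on the character variety of $\pi_1\G$.

\begin{lemma}\label{marginal}
Let $\Phi$ and $\Phi'$ be tame. The following hold in total variation, up to negligible errors.
\begin{enumerate}
\item The mass of $\nu[\Phi]$ is $\int\Phi$. Its marginal on a connected subgraph $\Theta$ is $\nu[\Phi_\Theta]$, where $\Phi_\Theta$ is obtained by integrating out the other edges.
\item Suppose that $\G$ has rank two and boundedly many edges, and that $\Phi_*$ and $\Phi'_*$ are supported on a fixed compact set of irreducible characters. Then $\|\nu[\Phi]-\nu[\Phi']\|\le\|\Phi_*-\Phi'_*\|$.
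\end{enumerate}
\end{lemma}
\begin{proof}
For (1), fix the frames and sum over the unwanted edges, one at a time, using Lemma \ref{count}. Then integrate over the unwanted frames. The omitted part of $X$ has negligible volume.

For (2), first ignore the depth restriction. Moving the $G$-components of the frames shows that $\nu[\Phi]$ depends only on the average $\bar\Phi$ of $\Phi$ over the gauge group. This group acts properly on irreducible labellings. So we may replace $\Phi$ and $\Phi'$ by $\bar\Phi\chi$ and $\bar\Phi'\chi$, where $\chi$ is a common tame cutoff with gauge average one. The frames move a distance $O((\log m)^3)$. Hence the depth restriction interferes only where some frame has depth between $\frac12(\log m)^5$ and $2(\log m)^5$. That part has negligible mass, by the proof of (1). Now apply (1) to $|\bar\Phi-\bar\Phi'|\chi$.
\end{proof}

\subsection{Proof of Proposition \ref{halve}}
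We first fix an auxiliary block $W_0$, then choose $m$, and finally let $|\partial W|$ tend to infinity. Constants may now depend on $W_0$, but not on $m$. Terms written $o(n)$ refer to the limit with $m$ fixed.

\medskip\noindent\textbf{Step 1.} \emph{We normalize the numbers of hinges.}
Let $\st(Q)$ be the vector that counts the hinges of a boundary $Q$ by isomorphism type. For admissible blocks with basic boundary, these vectors span a finite-dimensional space. Choose finitely many such blocks whose vectors form a basis, and let $W_0$ be their disjoint union. The coordinates of $\st(\partial W)$ are $O(|\partial W|)$. After adding copies of the basis blocks to $W$, we therefore have
\begin{equation}\label{normal}
\st(\partial W)=n\st(\partial W_0)+O(1),
\end{equation}
where $n$ is comparable to the original number of boundary faces.

\medskip\noindent\textbf{Step 2.} \emph{We express $\st(\partial W_0)$ through blocks carried by graphs.}
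A \emph{patch} is one of the following blocks, made from separate copies of the pieces of $W_0$:
\begin{itemize}
\item a single piece $\Pi$;
\item the two pieces adjacent to a glued face $P$, glued along $P$, denoted $D_P$;
\item the pieces around a good curve $c$, glued along the faces containing $c$, denoted $B_c$.
\end{itemize}
Patches are admissible and are carried by graphs. Let $e(\Pi)$ be the number of boundary curves of $\Pi$, and let $i(\Pi)$ be the number of its boundary faces that are glued in $W_0$. We claim that
\begin{equation}\label{patch}
\st(\partial W_0)=\sum_c\st(\partial B_c)-2\sum_P\st(\partial D_P)+\sum_\Pi\big(2i(\Pi)+1-e(\Pi)\big)\st(\partial\Pi).
\end{equation}

The hinges at the central curves of the $B_c$ give the left side. Every other hinge on the right comes from one piece, or from two pieces joined along a face $P$. A hinge of the second kind occurs once in $D_P$, and once in $B_{c'}$ for each of the other two curves $c'$ of $P$. These terms cancel.

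Finally, take a hinge of $\partial\Pi$, and suppose that $a$ of its two faces are glued in $W_0$. It occurs $e(\Pi)-1-2a$ times in the $B_{c'}$, and $i(\Pi)-a$ times in the $D_P$. Its total coefficient is therefore zero. This proves \eqref{patch}, which we abbreviate as $\st(\partial W_0)=\sum_Ba_B\st(\partial B)$.

\medskip\noindent\textbf{Step 3.} \emph{We add random layers.}
Subdivide all edges into four, so that the graphs carrying the patches have girth at least four. Only finitely many types of faces and hinges occur in $\partial W$ and in the boundaries of the patches. For these types fix, once and for all, a common number of layers with labels in $G$, as in Lemmas \ref{coarse} and \ref{isolate} with $t_*=t_N$. We call them the \emph{templates}. If a type has automorphisms, we apply its template through a uniformly random isomorphism.

The collars separate the fillings of different hinges. By induction on the layers, each hinge of the final boundary is therefore built from a single hinge or a single face of the original boundary.

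We now choose labels in $\Lambda$ at random. Give each new vertex an independent frame, Haar distributed in a fixed compact set. At an old end of a new edge, use a frame fixed with the template. Give each new edge an independent label, with probability proportional to $\varphi_e(g_e)\psi_{T-C_3}(h_e)$. Here $C_3$ is a constant chosen in Step 4, and $\varphi_e$ is a fixed bump near the template label. Its support is so small that the result is admissible, with standard boundary curves. By Lemma \ref{count}, the normalizing factors are bounded above and below independently of $m$.

From now on a hinge also records which of its cells are old, and the markings of its new vertices. We write $\st$ for the counting measure of such hinges. The expected value of $\st$ after the random layers is a linear function $\mathcal L$ of its value before them.

\medskip\noindent\textbf{Step 4.} \emph{We complete the distribution to one of the form $\nu[\Phi]$.}
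Let $B$ be a patch, carried by $\G$. Let $\G^+$ be $\G$ together with the random layers. For each edge of $\G$, draw an independent substitute label as in Step 3, with $G$-part very close to that of the true label. For a set $E$ of at most two edges of $\G$, let $B^E$ be the random block that keeps the true labels on $E$ and uses the substitutes on the rest of $\G$. The labels of the layers are left unchanged. The substitutes are so close to the true labels that $B^E$ is admissible.

By M\"obius inversion, there are integers $c_E$ such that $\sum_{E\supset F}c_E=1$ for each set $F$ of at most two edges. A final hinge contains a set $F$ of at most two old edges, by Lemma \ref{isolate}. Its type in $B^E$ depends only on $E\cap F$. For $F'\subset F$, the sum of the $c_E$ with $E\cap F=F'$ is $1$ if $F'=F$, and $0$ otherwise. Hence
\begin{equation}\label{mobius}
\mathcal L\st(\partial B)=\sum_Ec_E\,\mathbb E\st(\partial B^E).
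\end{equation}

The set $E$ is a forest, so $\G^+/E$ has the same labellings up to gauge as $\G^+$. Let $\Phi$ be a fixed product of bumps around the template labels of $\G^+/E$, somewhat wider than those used above. Put $\nu_{B,E}=\nu[\Phi]$, and forget the markings of the old vertices. If all the bumps are narrow enough, this is a measure on admissible blocks with the same combinatorics as $B^E$. Its mass is bounded, by Lemma \ref{marginal}. We claim that
\begin{equation}\label{dominate}
\operatorname{Law}(B^E)\le C\,\nu_{B,E}.
\end{equation}

Both sides use Haar measure at the new vertices. For $B^E$, the frames at an old vertex of $\G^+/E$ belong to a fixed finite set. Replace them by a single frame, varying in a small fixed neighborhood of one of them. Each $h_e$ then changes by bounded factors on the two sides. If $C_3$ is large, we get $\psi_{T-C_3}(h_e)\le C\psi_T(h'_e)$, because the volumes of balls in $H$ of radii $T-C_3$ and $T$ are comparable. The bumps in $G$ compare in the same way. Integrating over the varying frames proves \eqref{dominate}.

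Choose $C_4$ so that all the measures $C_4\nu_{B,E}-a_Bc_E\operatorname{Law}(B^E)$ are positive. From each of them draw independent blocks, as many as $n$ times its mass, rounded down. These blocks, together with $W$ and its random layers, form the \emph{first family}. By \eqref{normal}, \eqref{patch} and \eqref{mobius}, its expected hinge measure is
\begin{equation}\label{haar}
nC_4\sum_{B,E}\int\st(\partial B')\,d\nu_{B,E}(B')+o(n).
\end{equation}
The \emph{second family} is drawn in the same way from the measures $C_4\bar\nu_{B,E}$. These use the mirror templates and the conjugate bumps on the same graphs. Both families have $O(n)$ boundary faces.

\medskip\noindent\textbf{Step 5.} \emph{We add a layer whose faces can be matched.}
We describe the layer for the first family, and use the mirror rule for the second. All its tails are attached at new vertices, whose markings have been recorded.

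Take grids of mesh $m^{-30}$ in the space of lengths of a face, and in the space of lengths and gap of a hinge. Using Lipschitz partitions of unity, assign at random a nearby grid point to each face and each hinge. For the grid point of a face, choose a collar whose new curves satisfy \eqref{pin}. This is possible because, when the first slots are plain, their sums $\sigma$ are known to within $O(m^{-2})$ before the fillings are chosen. For the grid points of a hinge and its two faces, choose a filling by Lemma \ref{fine}. Each open curve now has a real value $t^0$ and a sum $\sigma^0$, determined by the grid points.

In each filling, let $b_0$ and $b_1$ be the open rims of two plain slots in the row at $c$. They lie on no common face. Let $\zeta$ denote independent variables with a fixed smooth, compactly supported, rotation-invariant density on $\C$. Put
\[
t(b_0)=t^0+m^{-10}\zeta,\qquad t=t^0+m^{-20}\zeta\quad\text{on the open curves other than the } b_0,b_1 .
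\]
Determine $t(b_1)$ by requiring that the true gap be closed exactly. By \eqref{M} and Lemma \ref{fine}, this has a holomorphic solution with bounded derivatives, and
\[
t(b_1)-t^0(b_1)=-\theta\big(t(b_0)-t^0(b_0)\big)+O(m^{-20}).
\]
Here $\theta$ is close to $1$ and depends only on the grid points. So, given everything except $t(b_0)$, the law of $t(b_1)$ is within $O(m^{-10})$, in total variation, of a fixed rotation-invariant law centered at $t^0(b_1)$. We conclude:
\begin{equation}\label{sym}
\parbox{0.85\textwidth}{Given the grid points, the law of the three values $t$ on any new boundary face is invariant under complex conjugation, up to $O(m^{-10})$ in total variation.}
\end{equation}

Given the earlier labels, the freely chosen values $t$ are holomorphic coordinates for the new labels modulo gauge. There are $O(\log m)$ chambers. By Lemma \ref{fine} and Cauchy's estimates, the coordinate change and its inverse have derivatives at most $\exp O(\log m)$. Add a smooth random gauge at the added vertices. We then get a probability density for the added edges which is tame as a function of all the labels involved. Choose the added frames and the labels in $\Lambda$ with the corresponding weight \eqref{weight}, normalized to have mass one. We do this first for the collars and then for the fillings. The normalizing factors differ negligibly from $1$.

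Next we number the corners. For each boundary curve in the first family, choose $j$ uniformly in $\{0,\dots,m-1\}$, and give the numbers $2j$ and $2j+1$ to its two faces in random order. In the second family use $2j+1$ and $2j+2$. All numbers are read modulo $2m$. In both families, each face receives three independent uniform numbers, one for each of its curves.

A face without the number $0$ is called a \emph{port}. To a face with a number $0$ we attach one more collar, called a \emph{cap}. Its tails are at new vertices, its new curves have $t=t_N+m^{-20}\zeta$, and its labels are drawn as above. For each curve of the capped face with a nonzero number, the face of the cap containing that curve is also a port. Statement \eqref{sym} holds for these ports as well.

The \emph{tag} of a port records its numbers and the values $\sigma^0$ of its numbered curves. In the second family we record $-\overline{\sigma^0}$ instead. For a port on a cap, the tag also records the combinatorial type of the capped face and its cap.

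Each port is built from a single hinge of the boundary of Step 4. So the expected measure of tagged, marked ports can be computed from \eqref{haar}. Fix $B$, $E$, the grid points, the numbers, and the position of the port. The old part of the port is at most one edge, and $\G$ has girth at least four. Therefore the port, with that edge contracted if it lies in $E$, is a subgraph $\Theta$ of rank two in the enlarged graph $\G^+/E$. By Lemma \ref{marginal}(1), it contributes a measure $\nu[\Phi_\Theta]$.

The corresponding term of the second family has the same graph and tag, the opposite cyclic order, and the conjugate function. A character of a free group of rank two is determined by three traces. So \eqref{sym} and Lemma \ref{marginal}(2) apply. There are only polynomially many grid points, so the negligible errors can be summed. Hence, after reversing the cyclic orders in the second family, the two expected measures of tagged, marked ports differ by $O(nm^{-9})+o(n)$.

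\medskip\noindent\textbf{Step 6.} \emph{We glue the ports.}
For fixed $m$, there are finitely many ports up to isomorphism, and their markings range over compact sets. Divide the markings of the new vertices into cells of diameter $1/m$. Each port depends on boundedly many of the independent choices, and each choice affects boundedly many ports, with bounds depending on $m$. So the law of large numbers applies to the number of ports in each cell, and to the number of caps. Fix an outcome in which all these numbers are within $o(n)$ of their expectations.

Glue ports of the first family to ports of the second that have the same tag, the same labels, and markings in the same cell. Only $O(nm^{-9})+o(n)$ ports remain unmatched. Put $F=n\log m$. Before gluing there were $O(F)$ faces and $O(F/m)+o(n)$ caps.

Along a book, the numbers run through $0,1,2,\dots$ and stop on reaching $2m$. The curves created by the caps have books of bounded length. Thus the gluing closes no book. Whenever a book has passed through $\sqrt m/100$ caps, we unglue its next port. This unglues $O(Fm^{-3/2})+o(n)$ ports.

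Consider a book that runs all the way from $0$ to $2m$. Apart from caps, it consists of $2m$ stretches, whose sums are alternately $\sigma^0$ and $-\overline{\sigma^0}$, up to $O(m^{-10})$. The real parts of matched caps also cancel, by the choice of tags. So \eqref{pin} shows that the gap satisfies
\[
|\Re\omega|<100,\qquad \tfrac12\sqrt m<\Im\omega<2\sqrt m .
\]
There are $O(F/m)$ such books. An interrupted book satisfies the same bound on $\Re\omega$, and has $\frac12\sqrt m<\Im\omega=O(m)$. The curves created by the caps are standard. We have therefore obtained an admissible block with
\begin{equation}\label{gain}
\sum\Im\omega=O(Fm^{-1/2})+o(n).
\end{equation}

Its boundary faces have a bounded number of edges. By construction they have markings with lengths and depths $O(T)$. Each boundary curve contains a new vertex, and the marking of that vertex changes by at most $1/m$ at each glued port. So at each hinge the two markings differ by $O(1)$ at one vertex, and by $O(T)$ at all vertices. The boundary thus has size $O(T)$.

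By Proposition \ref{reduce} and \eqref{gain}, the block extends to one with basic boundary and with at most
\[
C\,T^C(\log m)\,m^{-1/2}\,n+o(n)
\]
boundary faces. Since $T=(\log m)^6$, we can fix $m$ so that the coefficient of $n$ is as small as we like. Taking $n$ large proves Proposition \ref{halve}. \qed

\subsection{Closing Up}
We first choose an element that detects $K$ and $S$. Let $h\in H$ be diagonal and hyperbolic in every factor, and let $U$ be a small neighborhood of $1$ in $H$. The action of $h$ on $X$ is mixing, by the Howe--Moore theorem. So for large $j$ there is a $\gamma\in\Lambda$ with $H$-part in $Uh^jU$ and with $G$-part in any prescribed open set. We choose $\gamma$ to be the holonomy of a standard curve, with $(\tr\gamma)^2\notin\R$.

The trace of $\gamma$ is as large as we like at every place of $H$. In particular, $\tr\gamma^2$ is not integral at any prime of $S$. Also, no embedding $K\to\C$ other than the identity fixes $(\tr\gamma)^2$. Complex conjugation and the real embeddings cannot, because this number is not real. The remaining embeddings belong to places of $H$, where it is large. Hence $\tr\gamma^2$ generates $K$.

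Since $\Lambda$ is dense in $G$, there is a $\Lambda$-chamber with six standard curves, one of which has holonomy $\gamma$. Proposition \ref{reduce} extends it to an admissible block $W_*$ with basic boundary.

Start with $W_1=W_*$. Given $W_j$, add copies of $W_*$, at least one, until there are at least $n_0$ boundary faces. Then apply Proposition \ref{halve} to obtain $W_{j+1}$. The numbers $|\partial W_j|$ stay bounded, and there are finitely many types of basic hinges. Hence $\partial W_i\cong\partial W_j$ for some $i<j$.

Take the chambers of $W_j$ that are not in $W_i$. Using this isomorphism, glue the faces of $\partial W_j$ to the faces that were glued to $\partial W_i$. The two sides differ only by a uniform subdivision, which affects neither the parameters nor the octahedra. Each open book of $W_i$ is replaced by an open book of $W_j$ with the same hinge, and hence with the same gap. So the result is a block without boundary. It contains a copy of $W_*$.

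By Lemma \ref{manifold}, a component of this block gives a closed hyperbolic manifold $M$ whose group lies in $\Lambda/\pm1$ and contains a conjugate of $\gamma$. Its invariant trace field lies in $K$ and contains $\tr\gamma^2$, so it equals $K$. Its invariant quaternion algebra is a quaternion algebra over $K$ contained in $A$, so it equals $A$. All its traces are integral outside $S$, and $\gamma$ shows that $S(M)=S$.

Finally, $M$ is not arithmetic, since $H$ is nontrivial. So its commensurator is a lattice, and has only finitely many conjugacy classes of bounded translation length. There are infinitely many choices of $\tr\gamma^2$, all with bounded translation length. Therefore infinitely many commensurability classes occur. This proves Theorem \ref{precise}. \qed

\section{Proof of Lemmas \ref{coarse} and \ref{fine}}\label{fill}
A book with $k$ corners has $|\sigma|\ge k/4$. Its closing equation $\sigma=u$ can be written as
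\begin{equation}\label{close}
t=-4\pi^2/\sigma^2 .
\end{equation}
Consider the right side as a function of the various $t$ in the polydisc $|t|\le\epsilon_0$. Its modulus is $O(k^{-2})$, and so is its Lipschitz constant for the supremum norm. The implied constants are absolute. Fix $k_0$ so that, for $k\ge k_0$, these two quantities are at most $\epsilon_0$ and $1/2$.

\begin{proof}[Proof of Lemma \ref{coarse}]
In this proof all implied constants are absolute, until the final count of chambers.

\smallskip\noindent\textbf{Step 1.} \emph{The effect of one digit.}
Consider a slot whose sides have value $t_*$. Changing the value of its rim from $0$ to $t$ changes its parameter at $c$ by
\[
f(t)=\tfrac{i}{64}\,t\,\big(1+O(|t|+N^{-2})\big).
\]
Let $y$ be small, with $|\arg(y/i)|\le1/100$. We claim that there is a digit with $O(|y|^{-1/2})$ chambers, whose new open curves have value $t_*$, and whose rim satisfies $f(t)=y+O(|y|^{3/2})$.

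Solve $f(t')=y$, and let $u'$ correspond to $t'$. Then $|u'|$ is comparable to $|y|^{-1/2}$, and $|\Re u'|\le\Im u'/100$. A digit with $k$ chambers has
\[
\sigma(t)=M_1(t)+(k-1)M_2(t)+a .
\]
Here $M_1$ and $M_2$ are $i/2+O(|t|+N^{-2})$, and $a$ is any integer with $8|a|\le k-3$, produced by advancing the rods. Choose $k$ and $a$ so that $|\sigma(t')-u'|\le1$. This is possible with $k\ge k_0$ and $|a|\le k/50$. The contraction \eqref{close} moves $t'$ by $O(|u'|^{-3})$. So its fixed point lies within $O(|y|^{3/2})$ of $t'$, which proves the claim.

\smallskip\noindent\textbf{Step 2.} \emph{Choosing the digits.}
Reserve $J_0+J_1$ slots for digits, where $J_0$ is a large absolute constant and $J_1=\lceil3\log_2N\rceil$. Give their rims the provisional value $0$. Reserve one more slot, and give its rim the value $t_N$. Add the moves and a number of plain slots, with all remaining new curves of value $t_*$. Let $z$ be $\omega$ minus the sum of the parameters of this row.

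The real part of $z$ is bounded, independently of the number of slots. Indeed, there are at most $20$ moves, and the two end slots contribute $O(N^{-2})$. By \eqref{M}, every other slot has $\Re M=O(|\Im t(c)|)=O(|u|^{-3})$, since $c$ is good, and there are $O(|u|)$ slots. Each additional plain slot lowers $\Im z$ by between $1/4$ and $1$. So we can arrange that $Z\le\Im z\le Z+1$, where $Z$ is an absolute constant with $|\Re z|\le Z/1000$. For large $N$, this takes at least $N/10$ plain slots.

Write $z$ as a sum of $J_0+J_1$ positive multiples $y_j$ of itself. The first $J_0$ equal $z/(J_0+1)$. The later ones halve at each step, except that the last two are equal. Choose the digits in turn, aiming the $j$th at $y_j$ plus the error left by the previous ones. By Step 1, the error after the $j$th digit is $O(|y_j|^{3/2})$. So each target stays in the allowed sector, and the final error is $O(N^{-9/2})$. By \eqref{M}, we can remove it by changing the reserved rim by at most $N^{-4}$. The digits contain $O(N^{3/2})$ chambers in total, and there are at most $4\Im\omega$ slots.
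\end{proof}

\begin{proof}[Proof of Lemma \ref{fine}]
We first construct an approximate solution, one level at a time, starting from $c_0=c$. At level $j$, apply Lemma \ref{coarse} to the gap of $c_j$ with $t_*=0$. Let $c_{j+1}$ be the exceptional rim. It is standard, and its book has one corner. Its gap will be filled at the next level, without collars or moves, by rods attached at the two branch vertices.

For each other new open curve, compute the sum $\sigma$ that it will have once the next level is present. Only the first and last slots of that level contribute, and they are plain. So this computation does not depend on the digits chosen there. Set $u=i(2m\Im\sigma+\sqrt m)$ on each of these curves, which gives $t=O(m^{-2})$.

Now adjust the rims of the digits and $t(c_{j+1})$, so that the books of this level close again. By \eqref{close} and \eqref{M}, they change by $O(m^{-2})$. So $c_{j+1}$ is still standard, and we can continue. Each level has at most $C$ chambers.

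At level $J=\lceil C\log m\rceil$, surround $c_J$ by plain slots only, in such a number that $N\le\Im\sigma<N+1$. Assign values to its new open curves as before. All closing equations now hold except that of $c_J$. In the form \eqref{close}, this one fails by $O(N^{-3})$, with an absolute constant. The final sums $\sigma$ at the open curves differ from the computed ones by $O(m^{-2})$. So each new open curve satisfies an equation
\begin{equation}\label{open}
t=4\pi^2\big/\big(2m\Im\sigma+\sqrt m+b\big)^2,
\end{equation}
with a real constant $b=O(1/m)$ depending on the curve.

Keep these constants fixed. Consider the system formed by \eqref{close} for the inner books and \eqref{open} for the new open curves, omitting the equation at $c$. Its right side maps the polydisc $|t|\le\epsilon_0$ into itself and contracts distances by at least the factor $1/2$. So it has a unique fixed point, which satisfies \eqref{pin}.

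Each equation involves only curves whose levels differ by at most three from its own, and the approximate solution fails only at level $J$. Iterating from the approximate solution shows that the fixed point differs from it by $O(2^{-(J-j)/3})$ at level $j$. With a suitable constant in $J$, the sum at $c$ therefore changes by $O(m^{-30})$.

All values $t$ change by $O(N^{-3})$. The equation of $c_j$ has Lipschitz constant $O(N^{-2})$, so for $0<j<J$ the value $t(c_j)$ changes by only $O(N^{-5})$. These curves remain standard. The curve $c_J$ is good, because its sum $\sigma$ has imaginary part greater than $N-1$ and real part $O(N^{-2})$.

Finally, treat $t(c)$ and the values on the open curves as parameters, and keep only the equations \eqref{close} of the inner books. They form a uniform contraction that is holomorphic in all its variables. This gives the last statement.
\end{proof}

\section{Final Remark}
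Theorem \ref{precise} leaves Question \ref{ques} open only when $A\cong M_2(K)$ and the number of archimedean places of $K$ plus $|S|$ is two or three. When this number is one, the Bianchi groups give cusped examples, and no closed example exists. The restriction enters the construction only through Lemma \ref{thick}, which needs three factors in order to fill squares while avoiding the cusps of $X$. The smallest open case with integral traces is thus a cubic field with its matrix algebra.

All the manifolds constructed here are closed, and the choice of $W_0$ is not effective. We therefore get no information about the following.

\begin{question}
Is every non-real number field the invariant trace field of a cusped hyperbolic $3$-manifold? How does the least volume of a closed manifold realizing $(K,A,S)$ depend on the discriminants of $K$ and $A$ and on $S$?
\end{question}

\end{document}
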